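\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\setenumerate{label={\normalfont(\arabic*)}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Fields of characteristic 2 with $\hat u$-invariant $2^n-3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
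A recent theorem of Karpenko realizes every positive integer that is not of the form $2^n-1$ or $2^n-3$ as the largest dimension of an anisotropic nondegenerate quadratic form over some field. In characteristic $2$, the largest dimension of an arbitrary anisotropic form is a different invariant, denoted $\hat u$. It is finite only if the degree of imperfection is finite, and it never equals $5$ or $2^n-1$ with $n\geq 2$. We show that it takes the value $2^n-3$ for every $n\geq 4$. It follows that these integers, the first of which is $13$, are also $u$-invariants in characteristics $0$ and $2$. The proof studies rational classes in Morava $K$-theory modulo $4$ over function fields of smooth and of quasilinear quadrics.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field. We write $\hat u(F)$ for the supremum of the dimensions of the anisotropic quadratic forms over $F$, and $u(F)$ for the same supremum taken over the forms that are nondegenerate in the sense of \cite{EKM}.\footnote{In \cite{Baeza,MMW,MTW}, only nondegenerate forms of even dimension are counted in $u(F)$. We follow \cite{Karpenko4}.} The two agree unless $F$ has characteristic $2$. The problem of finding their possible values goes back to Kaplansky (\cite{Kaplansky}), who expected only powers of $2$ to occur. For $u$, Merkurjev obtained all even values (\cite{Merkurjev}), Izhboldin the value $9$ (\cite{Izhboldin}), and Vishik the values $2^n+1$ with $n\geq 3$ (\cite{Vishik2}). In 2026, Karpenko obtained first $11$, and then every integer not of the form $2^n-1$ or $2^n-3$, in any characteristic (\cite{Karpenko3,Karpenko4}).

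In characteristic $2$, these results give no finite values of $\hat u$. Indeed, we have
$$[F:F^2]\leq \hat u(F)\leq 2[F:F^2],$$
and an infinite tower of function fields of smooth quadrics has $[F:F^2]=\infty$. The powers of $2$ are values of $\hat u$, which doubles on passing to a field of Laurent series (see \cite{Baeza}), and Mammone, Tignol and Wadsworth constructed a field with $\hat u=6$ (\cite{MTW}). In the other direction, $\hat u$ is never $5$, nor $2^n-1$ with $n\geq 2$ (see \cite{MMW}). We know of no odd value greater than $1$ in the literature. There are two obstacles. To keep $[F:F^2]$ finite, one has to use function fields of quasilinear quadrics, which are nowhere smooth. Moreover, an algebra of exponent $2$ has index at most $[F:F^2]$, so a Clifford algebra of large index cannot be used to detect anisotropy, as it is in \cite{Merkurjev}.

Our main result (Theorem \ref{THMmain}) is that \emph{for every $n\geq 4$, there is a field $F$ of characteristic $2$ with}
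$$u(F)=\hat u(F)=2^n-3\qquad\text{and}\qquad [F:F^2]=2^{n-1}.$$
This is the largest odd value that the above restrictions allow for the given $[F:F^2]$. In particular, for $n\geq 2$, the integer $2^n-3$ is a value of $\hat u$ in characteristic $2$ if and only if $n\neq 3$. We also deduce that $2^n-3$ is a $u$-invariant in characteristic $0$ for all $n\geq 4$ (Corollary \ref{CORcharzero}), which settles one of the two families left open in \cite{Karpenko4}. Other values of $\hat u$ are not treated here.
\vspace{.5\baselineskip}

\noindent{\bf Overview.} In \S\ref{SECforms}, we show that the bound $\hat u\leq 2^n-3$ only needs to be checked on nondegenerate and on quasilinear forms. Section \ref{SECcycles} constructs a Morava $K$-theory of height $n-2$ with coefficients in $\Z/4$ over fields of characteristic $2$. It is imported from characteristic $0$ by the functor that Frankland and Spitzweck (\cite{FS}) and Primozic (\cite{Primozic}) used for the Steenrod algebra. In \S\ref{SECquadrics}, we define a property of forms of dimension $2^n-3$ that implies anisotropy and holds for the generic form. One half of it concerns an elementary class on an orthogonal Grassmannian, as in \cite{Vishik2}. The other half is a congruence modulo $4$ on the quadric.

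In \S\ref{SECquasilinear}, we show that the property survives over function fields of quasilinear quadrics. This uses the fact that cycles on such a quadric, when it is anisotropic, have even degree even over a separable closure. That fact was applied to Chow groups modulo $2$ by Karpenko (\cite{Karpenko2}) and by Scully and Zhu (\cite[\S 3]{SZ}). We need a refinement modulo $4$. Smooth quadrics are treated in \S\ref{SECsmooth}, and the fields are constructed in \S\ref{SECconstruction}. For the behaviour of Morava $K$-theory modulo $2$ over function fields of smooth quadrics in characteristic $0$, see the work of Lavrenov and Sechin (\cite{LS}).
\vspace{.5\baselineskip}

\noindent{\bf Terminology and Notation.} Throughout, $F$ is a field of characteristic $2$, and varieties are quasi-projective. A bar over a variety denotes scalar extension to a \emph{separable} closure. We write $\CH$ for Chow groups, and set $\Ch:=\CH/2$. The hyperplane class of a projective space is denoted $H$, and its restriction to a quadric is denoted $h$. We fix an integer $n\geq 4$ and set
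$$m:=2^{n-2}-1,\qquad\text{so that}\qquad m\geq 3\quad\text{and}\quad 2^n-3=4m+1.$$

\section{Preliminaries on Quadratic Forms}\label{SECforms}

Every quadratic form over $F$ can be written as
\begin{equation}\label{EQtype}
[a_1,b_1]\perp\cdots\perp[a_r,b_r]\perp\langle c_1,\dots,c_s\rangle,
\end{equation}
where $[a,b]$ is the form $ax^2+xy+by^2$. The pair $(r,s)$ is its \emph{type}, and the form is \emph{quasilinear} if $r=0$. An anisotropic form is nondegenerate exactly when $s\leq 1$. The form $\langle c_1,\dots,c_s\rangle$ is anisotropic exactly when the $c_i$ are linearly independent over $F^2$, and it then stays anisotropic over every separable extension. The next lemma is a variant of the argument that excludes the value $2^n-1$.

\begin{lemma}\label{LEMreduction}
Suppose that all nondegenerate forms and all quasilinear forms of dimension $2^n-2$ over $F$ are isotropic. Then $[F:F^2]\leq 2^{n-1}$ and $\hat u(F)\leq 2^n-3$.
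\end{lemma}

\begin{proof}
The degree $[F:F^2]$ is less than $2^n-2$ and is a power of $2$, whence the first assertion. Suppose that a form $\varphi$ as in \eqref{EQtype} is anisotropic of dimension $2^n-2$. Then $r\geq 1$ and $s\geq 2$, so $r+s\geq 2^{n-1}$. The $a_i$ and $c_j$ are linearly independent over $F^2$. Hence $[F:F^2]=2^{n-1}$, and these elements form a basis of $F$.

Let $\sigma:=\langle a_2,\dots,a_r,c_1,\dots,c_s\rangle$. Its values form an $F^2$-hyperplane of $F$. The group $F^\times$ permutes these hyperplanes transitively, since $\mathrm{Hom}_{F^2}(F,F^2)$ has dimension $1$ over $F$. After scaling $\varphi$, we may therefore assume that $\sigma$ is the diagonal form on the nontrivial square-free monomials in a $2$-basis $t_1,\dots,t_{n-1}$. Then $a_1=x^2+\sigma(v)$ for some $x\in F^\times$ and some vector $v$, and a change of basis gives $[a_1,b_1]\perp\sigma\simeq[1,b]\perp\sigma$ for some $b\in F$.

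The last form is the restriction of the Pfister form $\langle\!\langle t_1,\dots,t_{n-1}\rangle\!\rangle\otimes[1,b]$ to a subspace of dimension $2^{n-1}+1$. This Pfister form has dimension $2^n$ and is isotropic by hypothesis, hence hyperbolic. It follows that $\varphi$ is isotropic, a contradiction.
\end{proof}

\section{Preliminaries on Cycles}\label{SECcycles}

\subsection{A Substitute for Algebraic Cobordism}\label{SUBSECcobordism}

Let $\LL=\bigoplus_{k\geq 0}\LL^{-k}$ be the Lazard ring. Set $\Z[\mathbf b]:=\Z[b_1,b_2,\dots]$ and $B(x):=x+b_1x^2+b_2x^3+\cdots$. The formal group law $B(B^{-1}(x)+B^{-1}(y))$ defines an embedding $\LL\to\Z[\mathbf b]$. The preimage $I$ of $2\Z[\mathbf b]$ is the ideal generated by the coefficients of the universal series $[2](x)$ (see \cite{Quillen}).

\begin{proposition}\label{PROPtheory}
To every smooth variety $W$ over a field of characteristic $2$ and every closed subset $Z\subseteq W$, one can attach a graded $\LL$-module $T_Z(W)$ so that the following hold.
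\begin{enumerate}
\item $T$ is an oriented cohomology theory with supports. In particular, it has pullbacks, products, Chern classes, Gysin isomorphisms and projective pushforwards with their usual properties, and $T_Z(W)\to T(W)\to T(W\setminus Z)$ is exact. It is compatible with scalar extension and with directed unions of base fields.
\item There is a surjective morphism of oriented theories $T_Z(W)\to\CH_Z(W)$. Any homogeneous lifts of a set of homogeneous generators of the group $\CH_Z(W)$ generate $T_Z(W)$ over $\LL$.
\item There is a natural ring homomorphism $\mathbf c\colon T_Z(W)\to\CH_Z(W)[\mathbf b]$ that is linear over $\LL\to\Z[\mathbf b]$ and sends $c_1(\mathcal L)$ to $B(c_1(\mathcal L))$ for every line bundle $\mathcal L$. For $x\in T^q_Z(W)$, the class $\mathbf c(x)$ is the image of $x$ in $\CH^q_Z(W)$ plus terms of higher codimension.
\end{enumerate}
\end{proposition}

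\begin{proof}
Let $i$ and $j$ be the inclusions of the closed and the generic point of $\mathrm{Spec}(\Z_2)$. Consider the exact lax monoidal functor
$$\Psi:=i^*j_*\colon\mathrm{SH}(\mathbb Q_2)\to\mathrm{SH}(\mathbb F_2).$$
It commutes with all suspensions. By \cite[\S 4]{FS} (see \cite[\S 1]{Primozic}), the natural ring map $H\Z\to\Psi H\Z$ is the first summand in a decomposition $\Psi H\Z\simeq H\Z\oplus\Sigma^{-1,-1}H\Z$. We evaluate spectra over $\mathbb F_2$ on essentially smooth $\mathbb F_2$-schemes, such as $W$, by continuity (\cite[App. A]{Hoyois}). Motivic cohomology with supports vanishes in bidegrees $(p,q)$ with $p>2q$, so
\begin{equation}\label{EQvanishing}
(\Psi H\Z)^{2q,q}_Z(W)=\CH^q_Z(W),\qquad(\Psi H\Z)^{p,q}_Z(W)=0\quad\text{for }p>2q.
\end{equation}

Over $\mathbb Q_2$, let $M_k:=\MGL/f_k\MGL$ be the $k$th truncation for the slice filtration. Truncation is a localization of effective spectra at a tensor ideal, so the $M_k$ form a tower of commutative ring spectra. The ring maps $\MGL_{\mathbb F_2}\to\Psi\MGL\to\Psi M_k$ orient the $\Psi M_k$. In characteristic $0$, we have $M_1=H\Z$, and multiplication by $\LL^{-k}$ identifies the fibre of $M_{k+1}\to M_k$ with $\Sigma^{2k,k}H\Z\otimes\LL^{-k}$ (\cite{Spitzweck}, \cite[\S 8.3]{Hoyois}). By \eqref{EQvanishing}, we get exact sequences
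$$\CH_Z^{q+k}(W)\otimes\LL^{-k}\to(\Psi M_{k+1})^{2q,q}_Z(W)\to(\Psi M_k)^{2q,q}_Z(W)\to 0,$$
where the first map sends $x\otimes a$ to $a$ times a lift of $x$. The groups $(\Psi M_k)^{2q,q}_Z(W)$ thus stabilize for $k>\dim W-q$. We define $T^q_Z(W)$ to be their stable value. Then (1) is inherited from the oriented ring spectra $\Psi M_k$ (see \cite{Panin}), and (2) follows from the exact sequences.

For (3), take the ring map $\MGL\to H\Z[\mathbf b]$ over $\mathbb Q_2$ that classifies the orientation $B(c_1)$, truncate it, and apply $\Psi$.
\end{proof}

If $W$ is smooth, projective and cellular, then lifts of a homogeneous basis of $\CH(W)$ form an $\LL$-basis of $T(W)$. They generate by (2), and are independent by (3). In particular, $T(\mathrm{Spec}(F))=\LL$. For such varieties, the K\"unneth formula holds and $T$ is unchanged by scalar extension.

\subsection{Steenrod Operations}

Let $\St\colon T_Z(W)\to\CH_Z(W)$ be obtained from $\mathbf c$ by setting $b_1=1$ and $b_i=0$ for $i>1$. Let $S=\sum_jS^j$ be the total Steenrod operation on $\Ch_Z(W)$ constructed by Primozic. It is obtained by applying $\Psi$ to Voevodsky's reduced powers $P^j$ (\cite[\S 2]{Primozic}). In characteristic $0$, the operation $P^j$ multiplies a Thom class by the $j$th Chern class (\cite[\S 14]{Voevodsky}). It follows that $\St$ reduces to $S$ modulo $2$.

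We use the following results of \cite{Primozic} on smooth varieties. The operation $S$ is multiplicative. On $\Ch^c$, the operation $S^c$ is the square, and $S^j=0$ for $j>c$. For a morphism $f$ of smooth projective varieties with virtual tangent bundle $T_f$, we have the Riemann--Roch formula $S(f_*x)=f_*(c(-T_f)S(x))$. We also need the formula for $S^c$ with supports.

\begin{lemma}\label{LEMsquare}
Let $P\subset\PP^N$ be a quadric, possibly singular, and let $\beta\in\Ch^c_P(\PP^N)$. Then $S^c(\beta)=\beta^2$ in $\Ch^{2c}_P(\PP^N)$.
\end{lemma}

\begin{proof}
Let $\psi$ be an equation of $P$, and $V$ the total space of $\mathcal O(-2)$. Let $W\subset\mathbb A^1\times V$ be given by $t(1-t)=y\psi$. It is \'etale over $V$, hence smooth. The preimage of $P$ in $W$ is the disjoint union of the loci $W_0$ and $W_1$ on which $t=0$ and $t=1$, respectively. The map $v\mapsto(1-v\psi,\,v(1-v\psi))$ identifies $V$ with $W\setminus W_0$ over $\PP^N$. By symmetry, $W\setminus W_1\simeq V$ as well.

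By homotopy invariance, restriction from $W$ to $W\setminus W_0$ is then surjective on motivic cohomology in all bidegrees. Thus the last map in
$$\Ch_P(\PP^N)\simeq\Ch_{W_0}(W\setminus W_1)\simeq\Ch_{W_0}(W)\to\Ch(W)$$
is injective. All these maps respect products and $S$, so the assertion follows from the same assertion for $\Ch(W)$.
\end{proof}

\subsection{Morava $K$-Theory Modulo $4$}

By \cite{LT}, there is a unique formal group law over the Witt vectors of $\mathbb F_{m+1}$ with
\begin{equation}\label{EQtwoseries}
[2](x)=2x+x^{m+1}.
\end{equation}
By uniqueness, it has coefficients in $\Z_2$ and commutes with multiplication by $m$th roots of unity. It therefore defines a homomorphism $\theta\colon\LL\to\Z/4$ that kills $\LL^{-k}$ unless $m$ divides $k$. We set
$$A_Z(W):=T_Z(W)\otimes_{\LL}\Z/4\qquad\text{and}\qquad K_Z(W):=A_Z(W)/2.$$
These theories are graded by $\Z/m$. We write $\Fil^c$ for the image of $\bigoplus_{q\geq c}T^q$ in either of them. This filtration is multiplicative. By Proposition \ref{PROPtheory} (2), the part of $\Fil^c$ of degree $d$ is spanned by lifts of cycles whose codimension is at least $c$ and congruent to $d$ modulo $m$.

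Differentiating $\log(2x+x^{m+1})=2\log(x)$, and using that $4$ divides $m+1$, we get $\log'(x)\equiv\log'(x^{m+1})\pmod 2$. Hence $\log'(x)=\sum_k[\PP^k]x^k$ is $1$ modulo $2$, i.e.,
\begin{equation}\label{EQprojective}
[\PP^k]=0\ \text{ in }K(\mathrm{Spec}(F))=\mathbb F_2\quad\text{for all }k>0.
\end{equation}

\subsection{Rationality and Leading Terms}

Let $W$ be a smooth projective variety over $F$ such that $\overline W$ is cellular. An element of $\Ch(\overline W)$, $A(\overline W)$ or $K(\overline W)$ is \emph{rational} if it comes from $W$. These groups are unchanged by scalar extension, so we may also speak of rationality over an extension of $F$. The rational elements form graded subrings. The quotient $\Fil^c/\Fil^{c+1}$ is $\CH^c(\overline W)/4$ for $A$, and $\Ch^c(\overline W)$ for $K$. In both cases, the image in $\Ch^c(\overline W)$ of an element of $\Fil^c$ will be called its \emph{leading term}. It may be zero.

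\section{Rational Classes on Quadrics and Grassmannians}\label{SECquadrics}

\subsection{Split Quadrics}\label{SUBSECsplit}

Let $\iota\colon Q\to\PP^{D+1}$ be a smooth quadric of dimension $D\geq 2m$. For $0\leq b\leq D/2$, let $l_b$ be the class of the $b$-dimensional member of a fixed maximal flag of linear subspaces of $\overline Q$. Set $l_b:=0$ for $b<0$, so that $hl_b=l_{b-1}$. In each of our theories, the classes $h^a$ and $l_b$ with $0\leq a,b\leq D/2$ form a basis. By \eqref{EQtwoseries}, we have
\begin{equation}\label{EQpush}
\iota_*(h^a)=2H^{a+1}+H^{a+m+1}\qquad\text{and}\qquad\iota_*(l_b)=H^{D+1-b}
\end{equation}
in the theory $A$. If $a>D/2$, then $h^a$ lies in the span of the $l_b$ for reasons of filtration. As $\iota_*$ is injective on that span,
\begin{equation}\label{EQpowers}
h^a=2l_{D-a}+l_{D-a-m}\qquad\text{for }a>D/2.
\end{equation}

For $x,y\in K(\overline Q)$, let $\pair{x}{y}\in\mathbb F_2$ be the pushforward of $xy$ to the point. By \eqref{EQprojective} and \eqref{EQpush},
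\begin{equation}\label{EQpairing}
\pair{h^a}{l_b}=\delta_{a,b},\qquad\pair{h^a}{h^b}=\delta_{a+b,D-m},\qquad\pair{l_a}{l_b}=0\ \text{ if }a+b<D.
\end{equation}
We shall use the endomorphism
$$\pi(x):=x+\sum_{a+b=D-m}\pair{x}{h^a}h^b$$
of $K(\overline Q)$. It is the projector onto the complement of the Tate summands found in \cite{GLPS}. It is self-adjoint and is induced by a correspondence defined over $F$. By \eqref{EQpowers} and \eqref{EQpairing}, it kills every power of $h$, and
$$\pi(l_b)=l_b+h^{D-m-b},$$
which is zero for $b<D/2-m$. The classes $\pi(l_b)$ with $D/2-m\leq b\leq D/2$ thus form a basis of its image.

\subsection{Forms of Dimension $4m+1$}\label{SUBSECgrassmannian}

From now on, $q$ is a nondegenerate form of dimension $4m+1$ over $F$. Let $X$ be its quadric, which has dimension $4m-1$. Define a linear map
$$\lambda\colon A(\overline X)\to\Z/4,\qquad\lambda(l_m)=1,\quad\lambda(l_0)=2,$$
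by letting it vanish on all other basis elements. By \eqref{EQpowers}, we have $\lambda(h^a)=0$ for all $a$. The image of $\pi$ in $K(\overline X)$ has the basis
$$u_i:=l_{2m-i}+h^{m-1+i}\qquad(1\leq i\leq m).$$
The class $u_i$ has degree $i-1$. We have $hu_i=u_{i+1}$ for $i<m$, and $hu_m=0$. By \eqref{EQpairing}, the reduction of $\lambda$ modulo $2$ is $\pair{-}{u_1}$.

Let $Y$ be the variety of totally isotropic subspaces of dimension $2m$ for $q$, and $\mathcal E$ its tautological bundle. Let $f\colon\PP(\mathcal E)\to Y$ and $g\colon\PP(\mathcal E)\to X$ be the natural maps, and set
$$e_i:=f_*g^*(l_{2m-i})\in\CH^i(\overline Y)\qquad(1\leq i\leq 2m).$$
We recall the following from \cite[\S\S 85--86]{EKM}. The variety $\overline Y$ is smooth and cellular, $\CH^1(\overline Y)=\Z e_1$, and $c_i(\mathcal E)=(-1)^i2e_i$. In $\Ch(\overline Y)$, the $e_i$ are nonzero and $e_i^2=e_{2i}$ for $i\leq m$. In particular,
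\begin{equation}\label{EQepowers}
e_{m+1}=e_1^{m+1}=e_2^{(m+1)/2}\quad\text{in }\Ch(\overline Y).
\end{equation}
We let $\mathcal L$ be the line bundle on $\overline Y$ with first Chern class $e_1$, and set $z_i:=f_*g^*(u_i)\in K(\overline Y)$. The class $z_i$ has degree $i$.

\begin{lemma}\label{LEMgrassmannian}\
\begin{enumerate}
\item $S^1(e_m)=e_{m+1}$.
\item For $1\leq i\leq m$, the class $z_i+\delta_{i,m}$ lies in $\Fil^i$ and has leading term $e_i$.
\item Suppose that $e_1\in\Ch(\overline Y)$ is not rational. Then every rational element of $\Fil^{m+1}A(\overline Y)$ has a rational leading term.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The normal bundle of an $m$-dimensional linear subspace of $\overline X$ has odd degree $3m-2$, so $S^1(l_m)=l_{m-1}$. The class $c_1(T_f)=2mh+c_1(\mathcal E)$ is even, and the Riemann--Roch formula gives the result.

(2) The class $f_*g^*(l_{2m-i})$ lifts $e_i$. The class $f_*g^*(h^{m-1+i})$ is pulled back from the ordinary Grassmannian, so it is a polynomial in the Chern classes of $\mathcal E$. Its constant term is $[\PP^{m-i}]=\delta_{i,m}$. For $j\geq 1$, the class $c_j(\mathcal E)\in\Fil^jK(\overline Y)$ is homogeneous with zero leading term, and so lies in $\Fil^{j+m}\subseteq\Fil^{m+1}$.

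(3) Let $\xi$ be such an element. We may assume that it is homogeneous of degree $1$. By hypothesis, $\CH^1(Y)$ is the subgroup $2\Z e_1$ of $\CH^1(\overline Y)$. Thus $\xi=k\,c_1(\mathcal L^2)+\xi'$, where $k\in\Z$ and $\xi'$ comes from $\Fil^{m+1}A(Y)$. In $\Fil^1/\Fil^2=(\Z/4)e_1$, we get $2ke_1=0$. So $k$ is even, and $\xi$ and $\xi'$ have the same image in $K(\overline Y)$.
\end{proof}

\subsection{Admissible Forms}

\begin{definition}\label{DEFadmissible}
We say that $q$ is \emph{admissible} if:
\begin{itemize}
\item[(i)] the class $e_{m+1}\in\Ch(\overline Y)$ is not rational;
\item[(ii)] $\lambda$ vanishes on all rational elements of $A(\overline X)$.
\end{itemize}
\end{definition}

An admissible form is anisotropic, because a rational point of $X$ has class $l_0$. By \eqref{EQepowers}, condition (i) implies that neither $e_1$ nor $e_2$ is rational in $\Ch(\overline Y)$.

\begin{lemma}\label{LEMgeneric}
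Let $k$ be a field of characteristic $2$. Let $q$ be the form of dimension $4m+1$ whose coefficients are independent variables over $k$, and let $F$ be the field they generate. Then $q$ is admissible.
\end{lemma}

\begin{proof}
The varieties $X$ and $Y$ are the generic fibres of families over the affine space of all forms. The total spaces of these families are vector bundles over $\PP^{4m}$ and over the ordinary Grassmannian, respectively. The ring $\CH(X)$ is therefore generated by $h$, and $\CH(Y)$ by the Chern classes of $\mathcal E$. These Chern classes are even in $\CH(\overline Y)$, which gives (i). By Proposition \ref{PROPtheory} (2), the powers of $h$ span $A(X)$, which gives (ii).
\end{proof}

\section{Function Fields of Quasilinear Quadrics}\label{SECquasilinear}

In this section, $P\subset\PP^N$ is an anisotropic quasilinear quadric over $F$, with $N\geq 2m+2$. It is integral, and by Springer's theorem every cycle on it has even degree in $\PP^N$. The same holds for $\overline P$.

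Let $W$ be a smooth variety over $F$, and $\eta$ the generic point of $P$. The closed embedding $W_{F(P)}\to\mathrm{Spec}(\mathcal O_{\PP^N,\eta})\times W$ is an embedding of essentially smooth $\mathbb F_2$-schemes. Restriction, followed by the inverse of its Gysin isomorphism, gives a $T(W)$-linear map
$$\mu\colon T^{*+1}_{P\times W}(\PP^N\times W)\to T^*(W_{F(P)}).$$
It commutes with separable algebraic extension of $F$. The corresponding map of Chow groups is surjective, so $\mu$ is surjective by Proposition \ref{PROPtheory} (2). We also write $\mu$ for the induced map in the theory $A$.

\subsection{A Degree Formula Modulo $4$}

For $\beta\in A_{P\times W}(\PP^N\times W)$, write its image in $A(\PP^N\times W)$ as $\sum_kH^k\times\beta_k$, and set
$$\kappa(\beta):=\beta_{m+1}+2\beta_{2m+1}\in A(W).$$

\begin{lemma}\label{LEMdegree}
If $W=\mathrm{Spec}(F)$, then the maps $\mu,\kappa\colon A_P(\PP^N)\to\Z/4$ are equal.
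\end{lemma}

\begin{proof}
The bundle $\mathcal O(2)$ is trivial away from $P$, so $[2](H)$ comes from an element of $T^1_P(\PP^N)$. This element lifts the generator $[P]$ of $\CH^1_P(\PP^N)$, and both maps send it to $1$. By Proposition \ref{PROPtheory} (2), it remains to consider $\beta\in T^c_P(\PP^N)$ with $c\geq 2$. Here $\mu(\beta)\in\LL^{c-1}=0$, and we must show that $\kappa(\beta)=0$.

Write the image of $\beta$ in $T(\PP^N)$ as $\sum_{k=0}^{N-c}a_kH^{c+k}$ with $a_k\in\LL^{-k}$. Since $\theta(a_k)=0$ unless $m$ divides $k$, we may assume that $c$ is $m+1$ or $2m+1$. If $c=2m+1$, then $\kappa(\beta)=2a_0=0$, because $a_0$ is the degree of a cycle on $P$.

Let $c=m+1$. The class $\sum_k\mathbf c(a_k)B(H)^{c+k}$ is the image of $\mathbf c(\beta)$, so it is even. By induction on $k$, every $a_k$ then lies in the ideal $I$ of \S\ref{SUBSECcobordism}. Writing $[2](x)=\sum_jv_jx^{j+1}$ over $\LL$, we thus have
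$$a_k=\varepsilon_kv_k+\sum_{j<k}a_{kj}v_j\qquad\text{with }\varepsilon_k\in\Z\text{ and }a_{kj}\in\LL^{j-k}.$$
By \eqref{EQtwoseries}, this gives $\kappa(\beta)=2(\varepsilon_0+\varepsilon_m)$.

We now compute $\St(a_k)$ modulo $4$. The series $y+y^2$ is additive modulo $2$, so $\St(\LL^{<0})\subseteq 2\Z$. If $x=y+y^2$, then
$$\sum_j\St(v_j)x^{j+1}=2y+4y^2\equiv 2\sum_{i\geq 0}x^{2^i}\pmod 4.$$
Thus, modulo $4$, the integer $\St(a_k)$ is $2\varepsilon_k$ if $k+1$ is a power of $2$, and $0$ otherwise. The image of $\St(\beta)$ in $\CH(\PP^N)/4$ is therefore
$$2\sum_i\varepsilon_{2^i-1}(H+H^2)^{m+2^i}=2(H^m+H^{m+1}+\cdots+H^{2m})\sum_i\varepsilon_{2^i-1}\big(H^{2^i}+H^{2^{i+1}}\big).$$
The coefficient of $H^{2m+2}$ collects the terms of the last sum whose exponent lies in $[2,m+2]$. It equals $2(\varepsilon_0+\varepsilon_m)$.

On the other hand, by Lemma \ref{LEMsquare}, the component of $\St(\beta)$ in $\CH^{2m+2}_P(\PP^N)$ is the square of the Chow class of $\beta$ plus twice a cycle on $P$. Both summands have degree divisible by $4$. As $N\geq 2m+2$, we conclude that $\kappa(\beta)=0$.
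\end{proof}

\subsection{Descent of Rationality}

\begin{proposition}\label{PROPquasilinear}
Let $W$ be a smooth projective variety over $F$ such that $\overline W$ is cellular. If an element of $A(\overline W)$ is rational over $F(P)$, then it is rational over $F$.
\end{proposition}

\begin{proof}
The element is the image of $\mu(\alpha)$ for some $\alpha\in A_{P\times W}(\PP^N\times W)$. Since $\overline W$ is cellular, external products generate $\CH(\overline P\times\overline W)$. Over the separable closure, we can therefore write $\alpha=\sum_i\beta_i\times x_i$, where the $\beta_i$ are supported on $\overline P$ and $x_i\in A(\overline W)$. Lemma \ref{LEMdegree}, applied to $\overline P$, gives $\sum_i\mu(\beta_i)x_i=\sum_i\kappa(\beta_i)x_i$. The left side is the given element, and the right side is the image of $\kappa(\alpha)\in A(W)$.
\end{proof}

\begin{corollary}\label{CORquasilinear}
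If $q$ is admissible, then so is $q_{F(P)}$.
\end{corollary}

\begin{proof}
Condition (ii) follows from the proposition with $W=X$. Suppose that $e_{m+1}$ is rational over $F(P)$. It is then the leading term of an element of $\Fil^{m+1}A(\overline Y)$ that is rational over $F(P)$, and hence over $F$. By Lemma \ref{LEMgrassmannian} (3), this contradicts the admissibility of $q$.
\end{proof}

\section{Function Fields of Smooth Quadrics}\label{SECsmooth}

\subsection{A Computation with Steenrod Operations}

Part (1) of the next lemma is Vishik's Main Tool Lemma (\cite{Vishik1}), and part (2) is a boundary case of it. We give the proof in order to cover characteristic $2$. The method is that of Karpenko in \cite{Karpenko1}.

\begin{lemma}\label{LEMmaintool}
Let $Q$ be a smooth quadric of dimension $D$, and $W$ a smooth projective variety such that $\overline W$ is cellular and connected. Let $1\leq c\leq D/2$. Consider a rational element
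$$\sum_{a=0}^ch^a\times y_a+\varepsilon\,l_c\times 1\ \in\ \Ch^c(\overline Q\times\overline W),$$
where $y_a\in\Ch^{c-a}(\overline W)$ and $\varepsilon\in\mathbb F_2$, with $\varepsilon=0$ if $c<D/2$.
\begin{enumerate}
\item If $c<D/2$, then $y_0$ is rational. Consequently, every element of $\Ch^c(\overline W)$ that is rational over $F(Q)$ is rational over $F$.
\item If $c=D/2=m+1$, then $S^1(y_1)+\varepsilon y_0$ is rational.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\Ch^c(Q\times W)$ represent the element, and let $p$ be the projection to $W$. Let $c\leq e\leq D$. The class $p_*(h^{D-e}x)$ has codimension at most $0$, so its image under $S$ has no component of codimension $c$. As $c(T_Q)\equiv(1+h)^{D+2}\pmod 2$, the Riemann--Roch formula gives
$$\sum_{j=0}^c\binom{-e-2}{e-j}p_*\big(h^{D-j}S^j(x)\big)=0\quad\text{in }\Ch^c(W).$$
Choose integral lifts $x_j$ of the $S^j(x)$, taking for $x_c$ the square of a lift of $x$. The corresponding integral sum is then divisible by $2$ in $\CH^c(W)$. Since $\CH(\overline W)$ is torsion free, half of its image there is rational. We compute this half modulo $2$.

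If $j<D/2$, then $\frac12p_*(h^{D-j}\overline{x_j})$ is the coefficient of $h^j$ in $\overline{x_j}$. Modulo $2$, this is
$$\sum_a\binom{a}{j-a}S^a(y_a).$$
If $j=c=D/2$, then expanding the square gives $\sum_{a+b=c}y_ay_b+\varepsilon y_0$ modulo $2$. This is the displayed expression plus $\varepsilon y_0$, because $S^a(y_a)$ is zero for $a>c/2$ and is $y_a^2$ for $a=c/2$. For the same reason, the displayed expression vanishes when $j>c$. We may thus sum over all $j\leq e$, and Vandermonde's identity shows that
$$\sum_{a\leq c/2}\binom{-(e-a)-2}{e-a}S^a(y_a)+\binom{-e-2}{e-c}\varepsilon y_0$$
is rational. Now $\binom{-k-2}{k}=\pm\binom{2k+1}{k}$ is odd exactly when $k+1$ is a power of $2$.

In case (1), choose $e$ with $c\leq e<2c$ such that $e+1$ is a power of $2$. Then only $a=0$ contributes. The second assertion of (1) follows because $\Ch(Q\times W)\to\Ch(W_{F(Q)})$ is surjective. In case (2), choose $e=m+1$. Then only $a=1$ contributes.
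\end{proof}

\subsection{Quadrics of Dimension $4m$}

\begin{proposition}\label{PROPsmooth}
Let $P$ be a smooth quadric of dimension $4m$ over $F$. If $q$ is admissible, then so is $q_{F(P)}$.
\end{proposition}

\begin{proof}
Since $m+1<2m$, condition (i) holds over $F(P)$ by Lemma \ref{LEMmaintool} (1). Suppose that (ii) fails over $F(P)$.

The image of $\pi$ in $K(\overline P)$ has the basis
$$w_j:=l_{m+j}+h^{2m-j}\qquad(0\leq j\leq m).$$
The class $w_j$ has degree $-j$. We have $hw_j=w_{j-1}$ for $j>0$, and $hw_0=0$. By \eqref{EQpairing}, we also have $\pair{w_i}{w_j}=\delta_{i+j,m}$, except possibly when $i=j=m$.
\vspace{.5\baselineskip}

\noindent{\bf Claim.} There is a rational element $\alpha=\sum_{j=1}^mc_j\,w_j\times u_j$ of $K(\overline P\times\overline X)$, where $c_j\in\mathbb F_2$, such that $c_m=1$ and $c_1=0$.
\vspace{.5\baselineskip}

We first derive a contradiction from the claim. Let $\psi$ be a form defining $P$. By passing successively to the function fields of smooth quadrics of dimensions $4m,4m-2,\dots,2m+4$, we obtain an extension $E/F$ over which $\psi$ is the sum of $m-1$ hyperbolic planes and a form $\psi'$. By Lemma \ref{LEMmaintool} (1), the class $e_{m+1}$ is not rational over $E$. Until the contradiction is reached, we work over $E$.

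Let $Q$ be the quadric of $\psi'$, which has dimension $2m+2$. Let $U$ be a maximal totally isotropic subspace of the sum of the $m-1$ hyperbolic planes. The projective bundle $Z:=\PP(U\otimes\mathcal O_Q\oplus\mathcal O_Q(-1))$ over $Q$ maps to $P_E$. Pulling back to $Z$ and pushing forward to $Q$ defines a map $\rho\colon K(\overline P)\to K(\overline Q)$ that lowers degree and filtration by $m-1$. The section $\PP(\mathcal O_Q(-1))$ is the transversal zero locus of $\mathcal O_Z(-1)\to U\otimes\mathcal O_Z$, so its class is $h^{m-1}$. Hence $\rho(h^a)=h^{a-m+1}$ for $a\geq m-1$, and
$$\rho(w_j)\equiv h^{m+1-j}\pmod{\Fil^{2m+1-j}}.$$
Consider the rational element
$$\xi:=h\times 1+\sum_{j=1}^mc_j\,\rho(w_j)\times z_j\ \in\ K(\overline Q\times\overline Y).$$
It is homogeneous of degree $1$. By Lemma \ref{LEMgrassmannian} (2), and since $c_m=1$, it lies in $\Fil^{m+1}$. Its leading term is
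$$\sum_{j=1}^mc_j\,h^{m+1-j}\times e_j+\omega\times 1\qquad\text{for some }\omega\in\Ch^{m+1}(\overline Q).$$

By Lemma \ref{LEMmaintool} (1), the class $1\times e_1$ is not rational. So $\CH^1(Q\times Y_E)$ is generated by $h\times 1$ and $1\times 2e_1$. Modulo the image of $\Fil^{m+1}K(Q\times Y_E)$, the element $\xi$ is therefore a linear combination of $h\times 1$ and $1\times c_1(\mathcal L^2)$. In the theory $K$, we have $c_1(\mathcal L^2)=c_1(\mathcal L)^{m+1}$, which lies in $\Fil^{m+1}$ and has leading term $e_{m+1}$. It follows that $h\times 1$ does not occur in the combination. We obtain a rational element
$$x=\sum_{a=0}^{m+1}h^a\times y_a+\varepsilon\,l_{m+1}\times 1\ \in\ \Ch^{m+1}(\overline Q\times\overline Y)$$
with
$$y_0\in\{0,e_{m+1}\},\qquad y_1=c_me_m=e_m,\qquad y_m=c_1e_1=0.$$

Lift $x$ to an element of $T^{m+1}(Q\times Y_E)$. Let $\tilde y_a\in\Fil^{m+1-a}A(\overline Y)$ be the coefficient of $h^a$ in its image in $A(\overline Q\times\overline Y)$. This coefficient is homogeneous with leading term $y_a$. Push forward to $\PP^{2m+3}\times Y_E$ and take the coefficient of $H^{m+1}$. By \eqref{EQpush}, this shows that $\tilde y_0+2\tilde y_m$ is rational. As $y_m=0$, the class $\tilde y_m$ is an even multiple of $c_1(\mathcal L)$ modulo $\Fil^{m+1}$, so $2\tilde y_m\in 2\,\Fil^{m+1}$. Thus $\tilde y_0+2\tilde y_m$ lies in $\Fil^{m+1}$ and has leading term $y_0$. By Lemma \ref{LEMgrassmannian} (3), the class $y_0$ is rational, and so $y_0=0$. Lemma \ref{LEMmaintool} (2) and Lemma \ref{LEMgrassmannian} (1) now show that $S^1(e_m)=e_{m+1}$ is rational over $E$. This is the required contradiction.
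\vspace{.5\baselineskip}

We now return to $F$ and prove the claim. By assumption, $\lambda$ is nonzero on some element of $A(X_{F(P)})$. As $l_0$ and $l_m$ have degree $-1$, we may take this element to be homogeneous of degree $-1$. After doubling it if necessary, we may assume that its value under $\lambda$ is $2$. Lift it to a homogeneous element of $A(P\times X)$, and write the image of the lift over the separable closure as
$$\gamma=\sum_{a=0}^{2m}h^a\times x_a+\sum_{b=0}^{2m}l_b\times x'_b.$$
Then $\lambda(x_0)=2$. Pushing forward to $\PP^{4m+1}\times X$ and taking the coefficient of $H^{m+1}$, we see that $x_0+2x_m$ is rational. By condition (ii) over $F$, it follows that $\lambda(x_m)$ is odd.

Pass to the theory $K$. We have just shown that $\pair{\gamma}{l_m\times u_1}=1$. On the other hand, $\pair{\gamma}{h^{2m}\times u_1}=0$, since this is the value modulo $2$ of $\lambda$ on a rational class. Hence $\pair{\gamma}{w_0\times u_1}=1$. For reasons of degree, the rational element $(\pi\otimes\pi)(\gamma)$ has the form
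$$c_0\,w_0\times u_m+\sum_{j=1}^mc_j\,w_j\times u_j.$$
As $\pi$ is self-adjoint and fixes $w_0$ and $u_1$, pairing with $w_0\times u_1$ gives $c_m=1$. Multiplication by $h^m\times 1$ then shows that $w_0\times u_m$ is rational. So $\alpha:=\sum_{j=1}^mc_j\,w_j\times u_j$ is rational.

It remains to show that $c_1=0$. Let $t\in\{0,1\}$. On $P\times X\times X$, multiply the two pullbacks of $\alpha$ together and by $h^t\times 1\times h$. Pushing forward to $X\times X$, we get the rational element
$$\sum_{i,j}c_ic_j\pair{h^tw_i}{w_j}\,u_i\times hu_j=\sum_{\substack{i+j=m+t\\ 1\leq i\leq m,\ 1\leq j<m}}c_ic_j\,u_i\times u_{j+1}.$$
Apply $f_*g^*$ to both factors, and restrict to the diagonal of $Y\times Y$. This gives the rational element $\sum c_ic_jz_iz_{j+1}$ of $K(\overline Y)$, with the same range of summation. It is homogeneous of degree $t+1$. Since $0<t+1<m$, it comes from $\Fil^{t+1}K(Y)$, and so its leading term in $\Ch^{t+1}(\overline Y)$ is rational. By Lemma \ref{LEMgrassmannian} (2), only the summands with $i=m$ or $j+1=m$ contribute to that term. It is therefore
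$$c_1c_{m-1}e_1\quad\text{if }t=0,\qquad\qquad(c_1+c_2c_{m-1})e_2\quad\text{if }t=1.$$
Neither $e_1$ nor $e_2$ is rational, so $c_1c_{m-1}=0$ and $c_1=c_2c_{m-1}$. These two equations force $c_1=0$, and the claim is proved.
\end{proof}

\section{Construction of the Fields}\label{SECconstruction}

\subsection{Characteristic $2$}

We can now apply Merkurjev's tower construction.

\begin{theorem}\label{THMmain}
Let $n\geq 4$, and let $k$ be a field of characteristic $2$. Then there is an extension $F$ of $k$ with
$$u(F)=\hat u(F)=2^n-3\qquad\text{and}\qquad[F:F^2]=2^{n-1}.$$
\end{theorem}

\begin{proof}
By Lemma \ref{LEMgeneric}, there is an admissible form $q$ of dimension $4m+1=2^n-3$ over an extension $F_0$ of $k$. Suppose that $q$ is admissible over an extension $E$ of $F_0$. Let $\psi$ be an anisotropic form of dimension $4m+2$ over $E$ that is nondegenerate or quasilinear. Then $q$ is admissible over the function field of $\psi$. In the first case, this is Proposition \ref{PROPsmooth}. In the second, it is Corollary \ref{CORquasilinear} with $N=4m+1$. Admissibility also passes to directed unions of fields, by Proposition \ref{PROPtheory} (1).

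Given $F_i$, well-order the forms of dimension $4m+2$ over $F_i$ that are nondegenerate or quasilinear. Run through them in order, passing to the function field of each one that is still anisotropic, and taking unions at limit stages. Call the result $F_{i+1}$, and set $F:=\bigcup_iF_i$. Then $q_F$ is admissible, hence anisotropic, and $F$ satisfies the hypothesis of Lemma \ref{LEMreduction}. Thus
$$2^n-3\leq u(F)\leq\hat u(F)\leq 2^n-3\qquad\text{and}\qquad[F:F^2]\leq 2^{n-1}.$$
Finally, $q_F$ is anisotropic of type $(2m,1)$, so $[F:F^2]\geq 2m+1=2^{n-1}-1$. As $[F:F^2]$ is a power of $2$, it equals $2^{n-1}$.
\end{proof}

\subsection{Characteristic $0$}

Since the theorem bounds the dimensions of degenerate forms as well, it lifts to characteristic $0$. We use a standard argument with norms on valued vector spaces, in the form given by Tignol in \cite[\S 5]{CM}.

\begin{corollary}\label{CORcharzero}
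For every $n\geq 4$, there is a field of characteristic $0$ with $u$-invariant $2^n-3$.
\end{corollary}

\begin{proof}
Let $F$ be as in Theorem \ref{THMmain}. Take the fraction field of a Cohen ring of $F$, adjoin a compatible system of roots of $2$, and pass to a maximal immediate extension. This gives a maximally complete valued field $(E,v)$ of characteristic $0$, with value group $\mathbb Q$ and residue field $F$. Any lift of an anisotropic form over $F$ is anisotropic, so $u(E)\geq\hat u(F)$.

Conversely, let $\varphi$ be an anisotropic form on an $E$-vector space $V$. As $E$ is henselian, the function $x\mapsto\frac12v(\varphi(x))$ satisfies the ultrametric inequality (\cite[Prop. 12]{ET}). As $E$ is maximally complete with divisible value group, $V$ has a basis in which this function is the minimum of the valuations of the coordinates. In that basis, $\varphi$ has integral coefficients, and its reduction is an anisotropic form over $F$, possibly degenerate. Hence $\dim\varphi\leq\hat u(F)$.
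\end{proof}

\end{document}
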